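\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Col}{\operatorname{Col}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\MP}{\mathrm{MP}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bS}{\mathbb S}
\newcommand{\BB}{\mathbb B}
\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\Pow}{\mathcal P}
\newcommand{\DG}{\Diamond_G^{\infty}}

\title{Countably closed forcing and generic absoluteness\\ for third-order arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\delta$ be supercompact. We prove that any two extensions of $V$ by posets in $V_\delta$ have, up to elementary embedding, a common extension built by countably closed forcing. It follows that for inaccessible $\kappa>\delta$, the theory of $L(\Pow(\RR))$ after the L\'evy collapse $\Col(\omega_1,{<}\kappa)$ cannot be changed by any preliminary forcing in $V_\delta$, even one that collapses $\omega_1$. It also follows that every $\Sigma^2_2$ sentence that can be forced together with CH can be forced by countably closed forcing. Given a proper class of supercompact cardinals, the maximality principle for countably closed forcing, which implies $\Diamond$, fixes all of third-order arithmetic across all set-generic extensions.
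\end{abstract}

\section{Introduction}

Woodin proved that if there is a proper class of measurable Woodin cardinals, then all set-generic extensions satisfying CH agree on $\Sigma^2_1$ sentences (see \cite{L}). How much further can absoluteness go in the presence of CH? Under CH, third-order arithmetic is the theory of $H(\omega_2)$. As in \cite{W}, the $\Sigma^2_2$ sentences are then the $\Sigma_2$ sentences of that structure.

\subsection*{Previous results}

CH does not suffice for $\Sigma^2_2$ absoluteness \cite{AS}, and Steel asked whether $\Diamond$ does (see \cite{KLZ}). Woodin \cite{W} introduced the principle $\Diamond_G$, which says that $V$ and $V^{\Col(\omega_1,\RR)}$ satisfy the same $\Sigma^2_2$ sentences. Given a proper class of supercompact cardinals, he showed that $\Sigma^2_2$ absoluteness in $\Omega$-logic, conditioned on $\Diamond_G$, is equivalent to a determinacy hypothesis for games of length $\omega_1$. That hypothesis is not known to follow from large cardinals.

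The strongest result I know that is proved from large cardinals alone is Woodin's \emph{$\Sigma^2_2$ maximality theorem} \cite{KLZ}. If $\delta$ is a measurable Woodin cardinal, then a single forcing extension satisfies every $\Sigma^2_2$ sentence that can be forced together with CH by a poset in $V_\delta$. That extension collapses $\omega_1$. Larson and Shelah \cite{LS} used the stationary set splitting game to give a simple proof that maximality fails once a predicate for the nonstationary ideal is allowed.

For the full theory of $H(\omega_2)$ there are two kinds of result. Woodin's axiom $(*)$ gives absoluteness for arbitrary set forcing, but it refutes CH \cite{Wb}. The theorems of Viale \cite{V} and Audrito--Viale \cite{AV} include cases compatible with CH, but they compare a model only with its extensions by posets from the class for which the axiom is stated.

\subsection*{New results}

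The collapse $\Col(\omega,{<}\kappa)$ absorbs all small forcing, so the theory of its extension is trivially invariant under such forcing. The collapse $\Col(\omega_1,{<}\kappa)$ cannot absorb even a Cohen real. Nevertheless, the following holds.

\begin{theorem}\label{inv}
Let $\delta$ be supercompact and let $\kappa>\delta$ be inaccessible. For every poset $P\in V_\delta$, the model $L(\Pow(\RR))$ has the same theory in
\[
V^{\Col(\omega_1,<\kappa)}\qquad\text{and}\qquad V^{P*\dot{\Col}(\omega_1,<\kappa)}.
\]
Reals and universally Baire sets from $V$ may be used as parameters.
\end{theorem}

Universally Baire sets are always given their canonical interpretations in generic extensions. Next, Woodin's maximal $\Sigma^2_2$ theory can be reached without adding reals.

\begin{theorem}\label{max}
Let $\delta$ be supercompact. There is $\gamma<\delta$ with the following property. For every $\Sigma^2_2$ formula $\varphi$ and universally Baire set $A$, if $\CH+\varphi(A)$ holds in some set-generic extension of $V$, then it holds in $V^{\Col(\omega_1,\gamma)}$.
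\end{theorem}

We also obtain conditional absoluteness for arbitrary set forcing, using two axioms.
\begin{itemize}
\item $\DG$ says that CH holds and that every $\Sigma^2_2$ sentence forced by some $\Col(\omega_1,\gamma)$ is true. This is $\Diamond_G$ with no bound on the size of the collapse.
\item $\MP$ is Fuchs's maximality principle for $\sigma$-closed forcing \cite{F}. It is the scheme saying that a statement with parameters in $H(\omega_2)$ is true whenever some $\sigma$-closed poset forces it to hold in all further $\sigma$-closed extensions.
\end{itemize}
Both imply $\Diamond$. Every sufficiently large $\Col(\omega_1,\gamma)$ forces $\DG$. If $\kappa$ is regular and $V_\kappa\prec V$, then $\Col(\omega_1,{<}\kappa)$ forces $\MP$ \cite{F}.

\begin{theorem}\label{abs}
Assume there is a proper class of supercompact cardinals.
\begin{enumerate}
\item Any two set-generic extensions of $V$ satisfying $\DG$ have the same $\Sigma^2_2$ theory. It consists of the $\Sigma^2_2$ sentences that can be forced together with $\CH$.
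\item Any two set-generic extensions of $V$ satisfying $\MP$ agree on every sentence of third-order arithmetic.
\end{enumerate}
\end{theorem}

The nonstationary ideal is definable in $H(\omega_2)$. So Theorems~\ref{inv} and~\ref{abs}(2) give absoluteness at the level where \cite{LS} rules out maximality, and at every level $\Sigma^2_n$.

All three results come from one structure theorem.

\begin{theorem}\label{main}
Let $\delta$ be supercompact and let $P_0,P_1\in V_\delta$ be posets. In some set-generic extension $V^*$ of $V$ there are $V$-generic filters $g_i\subseteq P_i$ and elementary embeddings
\[
j_i:V[g_i]\longrightarrow M_i\subseteq V^*\qquad(i=0,1)
\]
into transitive classes, with the following property. For each $i$, the model $V^*$ is the union of an increasing chain of models, each of which is a $\sigma$-closed set-generic extension of $M_i$ and of all earlier models in the chain.
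\end{theorem}

\subsection*{Scope}

Some large cardinal hypothesis is needed in Theorem~\ref{inv}, as $L$ and its Cohen extension show. I do not settle Steel's question for $\Diamond$ itself. Theorem~\ref{abs}(1) reduces it to a question about $\sigma$-closed forcing alone, namely whether $\Diamond$ implies $\DG$ in every generic extension. The axioms $\DG$ and $\MP$ quantify over arbitrarily large posets, and Theorem~\ref{abs} is not a claim of $\Omega$-completeness. For third-order arithmetic, $\Omega$-completeness is impossible under the Strong $\Omega$ Conjecture (see \cite{W,KW}).

\subsection*{Method}

Over $V[g_i]$ we force with countable elementary submodels, ordered by end-extension below $\delta$. Each submodel carries a filter generic over it for the stationary tower of the \emph{other} model $V[g_{1-i}]$. We then build tower generics for both models by a back-and-forth construction. The construction makes the range of $j_i$, together with the other tower generic, generic over $M_i$ for this $\sigma$-closed poset. These data recover $V$ and both tower generics, so the two sides produce the same universe.

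End-extension arguments go back to Foreman--Magidor--Shelah \cite{FMS} and Woodin. Extending tower generics from one Woodin cardinal to another is a device from Woodin's proofs \cite{L,KLZ}. Supercompactness enters through Magidor's small embeddings \cite{M}.

\section{Preliminaries}

We write $j[X]$ for the pointwise image of $X$, and $W_\alpha$ for the $V_\alpha$ of a model $W$. For an interval $I$ of ordinals, $\Col(\omega_1,I)$ is the countable support product of the posets $\Col(\omega_1,\xi)$ for $\xi\in I$. We use three standard facts.

\begin{itemize}
\item[(F1)] A $\sigma$-closed forcing adds no $\omega$-sequences of ground model elements, so it preserves the $\sigma$-closure of ground model posets. The $H(\omega_2)$ of the ground model is $\Sigma_1$-elementary in that of the extension. Hence $\Sigma_2$ statements over $H(\omega_2)$ persist to $\sigma$-closed extensions.
\item[(F2)] If $\theta=\theta^{\aleph_0}$ is an infinite cardinal and $R$ is $\sigma$-closed of size at most $\theta$, then $R\times\Col(\omega_1,\theta)$ is forcing equivalent to $\Col(\omega_1,\theta)$. See \cite[\S14]{C}.
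\item[(F3)] Suppose that $\dot F$ is an $R$-name for a generic filter on a ground model poset $S$, and that $\|s\in\dot F\|\ne0$ for every $s\in S$. Then $s\mapsto\|s\in\dot F\|$ is a complete embedding into the completion of $R$. So for any generic $F\subseteq S$, forcing with the quotient gives an $R$-generic filter that interprets $\dot F$ as $F$.
\end{itemize}

Let $W$ be a transitive model of ZFC. The countable stationary tower $\QQ_{<\lambda}$ of $W$ consists of the sets $b\in W_\lambda$ that are stationary in $\Pow_{\omega_1}(\bigcup b)$. Stationarity means that every function $F:(\bigcup b)^{<\omega}\to\bigcup b$ has a closure point in $b$. The order is given by $b\le c$ iff $\bigcup c\subseteq\bigcup b$ and $Y\cap\bigcup c\in c$ for all $Y\in b$. Neither the order nor compatibility depends on $\lambda$. The following results are due to Woodin; see \cite[Chapter 2, especially \S2.7]{L}. Let $\lambda<\lambda'$ be Woodin cardinals of $W$.

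\begin{itemize}
\item[(T1)] A $W$-generic $H\subseteq\QQ_{<\lambda}$ gives an elementary embedding $j_H:W\to M_H$. The class $M_H$ is transitive and closed under $\omega$-sequences in $W[H]$, and $j_H(\omega_1^W)=\lambda=\omega_1^{W[H]}$. Every element of $M_H$ has the form $j_H(f)(j_H[W_\eta])$, where $\eta<\lambda$ and $f\in W$ has domain $\Pow_{\omega_1}(W_\eta)^W$. A condition $b$ is in $H$ iff $j_H[\bigcup b]\in j_H(b)$.
\item[(T2)] Let $a_\lambda$ be the set of countable $Y\prec W_{\lambda+1}$ such that for every predense $D\subseteq\QQ_{<\lambda}$ in $Y$ there is $b\in D\cap Y$ with $Y\cap\bigcup b\in b$. Then $a_\lambda$ is stationary and is compatible with every member of $\QQ_{<\lambda}$. In $\QQ_{<\lambda'}$, it forces that the generic filter restricts to a $W$-generic filter on $\QQ_{<\lambda}$.
\end{itemize}

If $H\subseteq H'$ are generic for $\QQ_{<\lambda}$ and $\QQ_{<\lambda'}$, then $H=H'\cap W_\lambda$. There is an elementary \emph{factor map} $k:M_H\to M_{H'}$, given by
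\[
k\bigl(j_H(f)(j_H[W_\eta])\bigr)=j_{H'}(f)(j_{H'}[W_\eta]).
\]
It satisfies $k\circ j_H=j_{H'}$ and maps countable sets pointwise. Therefore
\begin{equation}\label{factor}
k(j_H[X])=j_{H'}[X]\quad\text{whenever $X\subseteq W$ is a countable set in $W[H]$.}
\end{equation}

\begin{lemma}\label{extend}
Suppose that $b\le a_\lambda$ in $\QQ_{<\lambda'}$ is compatible with every member of $\QQ_{<\lambda}$. Then, by forcing with a quotient, every $W$-generic $H\subseteq\QQ_{<\lambda}$ can be extended to a $W$-generic $H'\subseteq\QQ_{<\lambda'}$ containing $b$. In particular, this holds for $b=a_\lambda$.
\end{lemma}

\begin{proof}
Apply (T2) and (F3) below $b$.
\end{proof}

\section{The countably closed poset}\label{poset}

Fix $\delta,P_0,P_1$ as in Theorem~\ref{main}. Let $\Lambda$ be the set of Woodin cardinals $\lambda\le\delta$ of $V$ such that $P_0,P_1\in V_\lambda$. Since $\delta$ is supercompact, $\delta\in\Lambda$ and $\Lambda\cap\delta$ is unbounded in $\delta$.

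Let $U$ be a $\Col(\omega,{<}\delta)$-generic extension of $V$. Choose $V$-generic filters $g_i\subseteq P_i$ in $U$. The members of $\Lambda$ remain Woodin in $V[g_i]$. If $V'\subseteq U$ is an extension of $V$ by a poset in $V_\delta$, then every member of $V'_\delta$ is countable in $U$. So $U$ contains $V'$-generic filters for all posets in $V'_\delta$. We use this without further comment.

For $\lambda\in\Lambda$, let $\bA^i_\lambda\in V$ be the iteration $P_i*\dot\QQ_{<\lambda}$, formed using all suitable names in $V_\lambda$. Then $\bA^i_\lambda=\bA^i_\delta\cap V_\lambda$. Its $V$-generic filters with first coordinate $g_i$ are the filters $g_i*H$, where $H$ is generic for the tower of $V[g_i]$.

Whenever a side $i\in\{0,1\}$ is fixed, we write
\[
W=V[g_i],\qquad \bA_\lambda=\bA^{1-i}_\lambda,\qquad
\cD_\lambda=\{D\in V: D\text{ is dense in }\bA_\lambda\},
\]
and $\QQ_{<\lambda}$ denotes the tower of $W$. Note that $\bA_\lambda$ belongs to the other side.

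Let $E(\gamma)=\{\nu+\omega:\nu\ge\gamma\}$. If $\mu\in E(\gamma)$, then the largest limit ordinal below $\mu$ is definable in $W_\mu$. Hence \emph{$Y\cap\mu$ is cofinal in $\mu$ for every $Y\prec W_\mu$.}

\begin{definition}
Work in $W$, and let $\gamma\in\Lambda$ and $\mu\in E(\gamma)$. A condition in $\PP(\gamma,\mu)$ is a pair $(Y,L)$ such that
\begin{enumerate}
\item $Y\prec (W_\mu,\in)$ is countable and $\bA_\gamma\in Y$;
\item $L$ is a filter on $\bA_\gamma\cap Y$ that meets every member of $\cD_\gamma\cap Y$.
\end{enumerate}
We put $(Y',L')\le(Y,L)$ iff $Y\subseteq Y'$, $L\subseteq L'$, and
\[
Y'\cap W_\alpha=Y\cap W_\alpha\quad\text{for all }\alpha\in Y\cap\gamma.
\]
\end{definition}

The coordinatewise union of a descending $\omega$-sequence of conditions is a condition, and it is the greatest lower bound of the sequence. In particular, $\PP(\gamma,\mu)$ is $\sigma$-closed.

\begin{lemma}\label{proj}
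Let $\nu<\mu$ be in $E(\gamma)$, and let $\PP'$ be the open set of conditions $(Y,L)\in\PP(\gamma,\mu)$ with $\nu\in Y$. The map $(Y,L)\mapsto(Y\cap W_\nu,L)$ is a projection from $\PP'$ to $\PP(\gamma,\nu)$, and its quotient is $\sigma$-closed.
\end{lemma}

\begin{proof}
The map is order preserving. Suppose that $(Y,L)\in\PP'$ and $(Y_1,L_1)\le(Y\cap W_\nu,L)$. Put
\[
Y'=\{f(s): f\in Y\text{ is a function and }s\in Y_1\cap\operatorname{dom}f\}.
\]
Constant functions show that $Y\subseteq Y'$. The identity functions on $W_\alpha$, for $\alpha\in Y\cap\nu$, show that $Y_1\subseteq Y'$.

To see that $Y'\prec W_\mu$, we use the Tarski--Vaught test. A finite tuple from $Y'$ can be written as $f(s)$, where $s\in Y_1$ and $f\in Y$ has domain $W_\alpha$ for some $\alpha\in Y\cap\nu$. If $W_\mu\models\exists x\,\varphi(x,f(s))$, then there is a witness in $W_\beta$ for some $\beta\in Y\cap\mu$. By elementarity, $Y$ contains a function $h:W_\alpha\to W_\beta$ that picks a witness for $f(t)$ whenever there is one in $W_\beta$. Then $h(s)\in Y'$ is a witness.

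Next, $Y'\cap W_\nu=Y_1$. Indeed, if $f(s)\in W_\nu$, then $s,f(s)\in W_\alpha$ for some $\alpha\in Y\cap\nu$. The function $f\cap(W_\alpha\times W_\alpha)$ belongs to $Y\cap W_\nu\subseteq Y_1$, so $f(s)\in Y_1$. Thus $(Y',L_1)$ extends $(Y,L)$ and is mapped to $(Y_1,L_1)$.

Finally, let $\Gamma\subseteq\PP(\gamma,\nu)$ be generic. The quotient consists of the conditions in $\PP'$ whose images lie in $\Gamma$. A descending $\omega$-sequence in the quotient belongs to $W$, and its union is mapped to the greatest lower bound of the images. That bound lies in $\Gamma$ by genericity.
\end{proof}

\section{Three lemmas}

Fix a side $i$. The first lemma lets one tower generic absorb what has been built on the other side.

\begin{lemma}\label{absorb}
Let $\lambda\in\Lambda\cap\delta$, let $H\in U$ be $W$-generic for $\QQ_{<\lambda}$, and let $x\in U$ be a subset of some $V_\alpha$ with $\alpha<\delta$. For all sufficiently large $\lambda'\in\Lambda\cap\delta$, there is a $W$-generic $H'\subseteq\QQ_{<\lambda'}$ in $U$ with $H\subseteq H'$ and $x\in W[H']$.
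\end{lemma}

\begin{proof}
By the factor lemma for the L\'evy collapse, there are $\rho<\delta$ and a $W[H]$-generic $h\subseteq\Col(\omega,\rho)$ in $U$ such that $x\in W[H][h]$. Let $\lambda'>\lambda,\rho$, and let $R\in W[H]$ be the quotient from Lemma~\ref{extend} with $b=a_\lambda$.

The poset $R$ makes $\Pow(\rho)^{W[H]}$ countable. So there is an $R$-name $\dot h$ for a $W[H]$-generic filter on $\Col(\omega,\rho)$. The set of $t$ with $\|t\in\dot h\|=0$ cannot be dense, so there is $s$ such that $\|t\in\dot h\|\ne0$ for all $t\le s$. A finite change to $h$ arranges that $s\in h$, without changing $W[H][h]$. By (F3), applied below $s$ and $\|s\in\dot h\|$, some $R$-generic filter in $U$ interprets $\dot h$ as $h$. This filter gives $H'$.
\end{proof}

The second lemma is the main step. It meets a dense subset of the image of $\PP(\gamma,\mu)$ by a condition whose model is exactly the pointwise image of $W_\mu$.

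\begin{lemma}\label{steer}
Let $\varepsilon<\lambda<\gamma<\lambda'$ be in $\Lambda\cap\delta$, and let $\mu\in E(\gamma)$ with $\mu<\lambda'$. Suppose that
\begin{itemize}
\item $H\in U$ is $W$-generic for $\QQ_{<\lambda}$;
\item $K\in W[H]$ is $V$-generic for $\bA_\varepsilon$;
\item $\eta<\lambda$, and $d\in W$ maps $\Pow_{\omega_1}(W_\eta)^W$ to dense subsets of $\PP(\gamma,\mu)$.
\end{itemize}
Then there are a $W$-generic $H'\subseteq\QQ_{<\lambda'}$ in $U$ and a $V$-generic $K'\subseteq\bA_\gamma$ in $W[H']$ such that $H\subseteq H'$, $K\subseteq K'$, and
\[
\bigl(j_{H'}[W_\mu],\,j_{H'}[K']\bigr)\in j_{H'}(d)\bigl(j_{H'}[W_\eta]\bigr).
\]
\end{lemma}

\begin{proof}
The set $K$ is countable in $W[H]$, so $j_H[K]\in M_H$. We may increase $\eta$ below $\lambda$, composing $d$ with the restriction map. So assume that $\varepsilon+1<\eta$ and that
\[
j_H[K]=j_H(f)(j_H[W_\eta])
\]
for some $f\in W$.

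Work in $W$. Call $z\in\Pow_{\omega_1}(W_\eta)$ \emph{good} if $f(z)$ is a filter on $\bA_\varepsilon\cap z$ meeting every member of $\cD_\varepsilon\cap z$. Let $b$ be the set of countable $Y\subseteq W_\mu$ such that
\begin{enumerate}
\item[(a)] $Y\cap W_{\lambda+1}\in a_\lambda$;
\item[(b)] if $z=Y\cap W_\eta$ is good, then $(Y,L)\in d(z)$ for some $L\supseteq f(z)$.
\end{enumerate}

\begin{claim}
The set $b$ is stationary and is compatible with every $c\in\QQ_{<\lambda}$.
\end{claim}

Fix $c\in\QQ_{<\lambda}$ and $F:W_\mu^{<\omega}\to W_\mu$. We need $Y\in b$, closed under $F$, with $Y\cap\bigcup c\in c$. Let $\chi$ be a large regular cardinal. By (T2) there is a countable $Z\prec H(\chi)$ such that
\[
Z\cap W_{\lambda+1}\in a_\lambda\qquad\text{and}\qquad Z\cap\textstyle\bigcup c\in c,
\]
and such that $Z$ contains $F$, $P_{1-i}$, $\varepsilon$, $\eta$, $\lambda$, $\gamma$, $\mu$ and the ground model set $V_{\lambda'}$. Put $Y_0=Z\cap W_\mu$ and $z=Z\cap W_\eta$. If $z$ is not good, then $Y=Y_0$ works.

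Suppose that $z$ is good. The transitive collapse of $Z\cap V_{\lambda'}$ is a countable model of ZFC. The image of $f(z)$ under the collapse is generic over this model for its version of $\bA_\varepsilon$. Apply Lemma~\ref{extend} to the tower coordinate of this generic; the required quotient generic exists in $W$ because the model is countable. Undoing the collapse gives a filter $L_0\supseteq f(z)$ on $\bA_\gamma\cap Z$ that meets every member of $\cD_\gamma\cap Z$. Thus $(Y_0,L_0)\in\PP(\gamma,\mu)$. Choose
\[
(Y,L)\le(Y_0,L_0)\quad\text{in }d(z).
\]
Since $\lambda+1\in Y_0\cap\gamma$, we have $Y\cap W_{\lambda+1}=Z\cap W_{\lambda+1}$. Hence $Y\cap W_\eta=z$, $Y\in b$, and $Y\cap\bigcup c\in c$.

It remains to check that $Y$ is closed under $F$. Let $s\in Y^{<\omega}$. Since $Z\cap\mu$ is cofinal in $\mu$, the pair $(s,F(s))$ lies in $W_\alpha$ for some $\alpha\in Z\cap\mu$. The partial function $F\cap W_\alpha$ belongs to $Y_0$, and hence to $Y$. As $Y\prec W_\mu$, it follows that $F(s)\in Y$. This proves the claim.

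By Lemma~\ref{extend}, choose a $W$-generic $H'\subseteq\QQ_{<\lambda'}$ in $U$ with $H\cup\{b\}\subseteq H'$, and write $j=j_{H'}$. By \eqref{factor}, $j(f)(j[W_\eta])=j[K]$. This is a filter on $j[\bA_\varepsilon]$ meeting every member of $j[\cD_\varepsilon]$, so $j[W_\eta]$ is good in the sense of $M_{H'}$.

Since $j[W_\mu]\in j(b)$, clause (b) gives $L\in M_{H'}$ such that
\[
j[K]\subseteq L\qquad\text{and}\qquad(j[W_\mu],L)\in j(d)(j[W_\eta]).
\]
Then $L$ is a filter on $j[\bA_\gamma]$ meeting every member of $j[\cD_\gamma]$. So $K'=j^{-1}[L]$ is as required.
\end{proof}

The third lemma is Magidor's reflection argument \cite{M}.

\begin{lemma}\label{reflect}
Let $\theta>\delta$ be a limit ordinal, and let $s\in W$ be a subset of $W_\theta$ of size less than $\delta$ in $W$. Then $W$ contains an elementary embedding $\pi:W_{\bar\theta}\to W_\theta$, with $\bar\theta<\delta$ and critical point $\gamma\in\Lambda$, such that
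\[
s\subseteq\ran\pi,\qquad\pi(\gamma)=\delta,\qquad
\pi(\bA_\gamma)=\bA_\delta,\qquad\pi(\cD_\gamma)=\cD_\delta.
\]
\end{lemma}

\begin{proof}
Let $e:V\to N$ be a $|V_\theta|$-supercompactness embedding with critical point $\delta$. It lifts to $e:W\to N[g_i]$, and $N[g_i]$ is closed under $|W_\theta|$-sequences in $W$. We have $e(s)=e[s]$ and $\delta\in e(\Lambda)$. The image under $e$ of the function $\lambda\mapsto(\bA_\lambda,\cD_\lambda)$ takes the value $(\bA_\delta,\cD_\delta)$ at $\delta$. So in $N[g_i]$, the map $e\restriction W_\theta$ witnesses the conclusion for the images of all the parameters. Now apply elementarity.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{construction}

\subsection*{Step 1: the two tower generics}

In $U$, let $\bS$ be the set of pairs $(h_0,h_1)$ such that each $h_i$ is generic for the tower of $V[g_i]$ of some height in $\Lambda\cap\delta$. The two heights may differ. Order $\bS$ by coordinatewise reverse inclusion.

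A \emph{task} is a tuple $(i,\mu,s,\eta,d)$ as follows, in the notation for side $i$:
\begin{itemize}
\item $\mu\in E(\delta)$, and $s\in W$ is a subset of $W_\mu$ of size less than $\delta$ in $W$;
\item $\eta<\delta$, and $d\in W$ maps $\Pow_{\omega_1}(W_\eta)^W$ to dense subsets of $\PP(\delta,\mu)$.
\end{itemize}
A condition $(h_0,h_1)$ \emph{fulfills} this task if there is an embedding $\pi:W_{\bar\theta}\to W_{\mu+\omega}$ as in Lemma~\ref{reflect}, with critical point $\gamma>\eta$, such that:
\begin{enumerate}
\item[(i)] $s\subseteq\ran\pi$, and there are $\bar\mu,\bar d$ with $\pi(\bar\mu)=\mu$ and $\pi(\bar d)=d$;
\item[(ii)] $h_{1-i}$ has height $\gamma$, $h_i$ has height greater than $\bar\theta$, and $K'=g_{1-i}*h_{1-i}$ belongs to $W[h_i]$;
\item[(iii)] $\bigl(j_{h_i}[W_{\bar\mu}],\,j_{h_i}[K']\bigr)\in j_{h_i}(\bar d)\bigl(j_{h_i}[W_\eta]\bigr)$.
\end{enumerate}

\begin{claim}
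For each task, the conditions that fulfill it are dense in $\bS$.
\end{claim}

\begin{proof}
Let $(h_0,h_1)$ be given. Let $\varepsilon$ be the height of $h_{1-i}$, and put $K=g_{1-i}*h_{1-i}$. By Lemma~\ref{absorb}, extend $h_i$ to a generic $H$ of height $\lambda>\varepsilon,\eta$ with $K\in W[H]$.

By Lemma~\ref{reflect}, choose $\pi$ whose range includes $s\cup(\lambda+1)\cup\{\mu,d\}$. Its critical point $\gamma$ exceeds $\lambda$. By elementarity, $\bar\mu\in E(\gamma)$ and $\pi(\PP(\gamma,\bar\mu))=\PP(\delta,\mu)$. So $\bar d$ maps $\Pow_{\omega_1}(W_\eta)^W$ to dense subsets of $\PP(\gamma,\bar\mu)$. Apply Lemma~\ref{steer} to $H$, $K$, $\bar\mu$ and $\bar d$, with any $\lambda'\in\Lambda\cap\delta$ above $\bar\theta$.
\end{proof}

Force with $\bS$ over $U$. Each of these dense sets belongs to $U$, so the generic filter fulfills every task. Let $H_0,H_1$ be the unions of its two coordinates, and let $G_i=g_i*H_i$.

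Each $G_i$ is a $V$-generic filter on $\bA^i_\delta$. To see this for $G_{1-i}$, let $D\in\cD_\delta$ and consider a task for side $i$ with $D\in s$. The filter $K'\subseteq G_{1-i}$ in (ii) meets $\pi^{-1}(D)=D\cap V_\gamma$.

Let $j_i:V[g_i]\to M_i$ be the embedding given by $H_i$, and put
\[
V^*=V[G_0,G_1].
\]
The iteration $\Col(\omega,{<}\delta)*\dot\bS$ has a dense subset of size $\delta$. Let $\BB$ be the complete subalgebra of its completion generated by the values $\|q\in\dot G_i\|$. We may take $\BB\in V_{\delta+\omega}$. Then $V^*=V[G_\BB]$ for a $V$-generic $G_\BB\subseteq\BB$. The filter $G_\BB$ is computed from $G_0$ and $G_1$ by recursion on the stages in which $\BB$ is generated \cite[Chapter 15]{J}. This recursion uses only parameters from $V_{\delta+\omega}$.

\subsection*{Step 2: generic filters over $M_i$}

Fix a side $i$, and write $j=j_i$, $M=M_i$ and $G=G_{1-i}$. Let $\mu\in E(\delta)$. Suppose that $\sigma\in W$ is a subset of $W_\mu$ of size less than $\delta$ in $W$, and that $\sigma\cap W_\delta=W_\gamma$ for some $\gamma<\delta$. Put
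\[
p_\sigma=\bigl(j[\sigma],\,j[G\cap\sigma]\bigr).
\]
Call $\sigma$ \emph{$\mu$-suitable} if $p_\sigma\in j(\PP(\delta,\mu))$. Let $\Gamma_\mu$ be the set of conditions in $j(\PP(\delta,\mu))$ that lie above $p_\sigma$ for some $\mu$-suitable $\sigma$. Clearly $\Gamma_\mu\in V^*$.

If $\sigma\subseteq\sigma'$ are both $\mu$-suitable, then $p_{\sigma'}\le p_\sigma$. Indeed, for $\alpha\in\sigma\cap\delta$, both $j[\sigma]$ and $j[\sigma']$ meet $j(W_\alpha)$ in exactly $j[W_\alpha]$.

\begin{claim}
Let $D\in M$ be dense in $j(\PP(\delta,\mu))$, and let $s\in W$ be a subset of $W_\mu$ of size less than $\delta$ in $W$. There is a $\mu$-suitable $\sigma\supseteq s$ with $p_\sigma\in D$.
\end{claim}

\begin{proof}
Write $D=j(d)(j[W_\eta])$, where every value of $d$ is dense. Take a condition in the $\bS$-generic filter that fulfills $(i,\mu,s,\eta,d)$, with witness $\pi$. Then $K'=G\cap V_\gamma$. Applying the factor map from $M_{h_i}$ to $M$ to (iii), and using \eqref{factor}, we get
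\begin{equation}\label{small}
\bigl(j[W_{\bar\mu}],\,j[K']\bigr)\in j(\bar d)(j[W_\eta]).
\end{equation}
Let $\sigma=\pi[W_{\bar\mu}]$. Then $s\subseteq\sigma$ and $\sigma\cap W_\delta=W_\gamma$, so $G\cap\sigma=K'$.

Now apply $j(\pi)$ to \eqref{small}. The map $j(\pi)$ acts pointwise on sets that are countable in $M$, and it sends $j(x)$ to $j(\pi(x))$. Also, $\pi$ fixes $K'$ pointwise. So the left side of \eqref{small} is sent to $p_\sigma$. Since $\eta<\gamma$, we have $\pi(\bar d(z))=d(z)$ for every $z$ in the domain of $d$. So the right side is sent to $D$.
\end{proof}

The claim shows that $\Gamma_\mu$ is directed and meets every dense set in $M$. Thus
\[
N^i_\mu=M[\Gamma_\mu]\subseteq V^*
\]
is a $\sigma$-closed generic extension of $M$.

Let $\nu<\mu$ be in $E(\delta)$. If $\sigma$ is $\mu$-suitable and $\nu\in\sigma$, then the image under $j$ of the projection in Lemma~\ref{proj} sends $p_\sigma$ to $p_{\sigma\cap W_\nu}$. These conditions $p_\sigma$ generate $\Gamma_\mu$. So the generic filter induced by $\Gamma_\mu$ is contained in $\Gamma_\nu$, and therefore equals it. By Lemma~\ref{proj}, $N^i_\mu$ is a $\sigma$-closed extension of $N^i_\nu$.

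\subsection*{Step 3: the union is $V^*$}

By the last claim, the union of the first coordinates of $\Gamma_\mu$ is $j[W_\mu]$, and the union of the second coordinates is $j[G]$. Taking the transitive collapse of $j[W_\mu]$, we see that $N^i_\mu$ contains $W_\mu$ and $j\restriction W_\mu$. It therefore contains $g_i$, the filter $G=G_{1-i}$, and
\[
H_i=\{b\in\QQ_{<\delta}: j[\textstyle\bigcup b]\in j(b)\}.
\]
So $N^i_\mu$ contains $G_0$, $G_1$ and every element of $V_\mu$. Hence it contains $G_\BB$, and with it the value of every $\BB$-name in $V_\mu$. It follows that
\[
V^*=\bigcup_{\mu\in E(\delta)}N^0_\mu=\bigcup_{\mu\in E(\delta)}N^1_\mu .
\]
This proves Theorem~\ref{main}.\qed

\medskip
We record some further properties of the construction.

\begin{lemma}\label{extra}
For $i=0,1$ the following hold.
\begin{enumerate}
\item $M_i$ and $V^*$ have the same $\omega$-sequences of ordinals, and $\delta$ is the $\omega_1$ of both.
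\item Let $\kappa>\delta$ be inaccessible in $V$. Then $j_i(\kappa)=\kappa$ and $V^*_\kappa\subseteq\bigcup_{\mu<\kappa}N^i_\mu$. For $\mu<\kappa$, the poset giving $N^i_\mu$ has size less than $\kappa$ in $M_i$.
\item If $A\in V$ is universally Baire, then $j_i$ sends its interpretation in $V[g_i]$ to its interpretation $A^*$ in $V^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (T1), (F1) and Step 3.

For (2), counting the functions in (T1) shows that $j_i(\alpha)<\kappa$ for all $\alpha<\kappa$. Each such function into $\kappa$ is bounded, so $j_i(\kappa)=\kappa$. This also gives the bound on the posets. Every element of $V^*_\kappa$ has a $\BB$-name in $V_\kappa$, so Step 3 gives the inclusion.

For (3), take trees $T,S\in V$ with $A=p[T]$ whose projections are complementary in $V^*$. Then $p[T]\subseteq p[j_i(T)]$ and $p[S]\subseteq p[j_i(S)]$. The projections of $j_i(T)$ and $j_i(S)$ are disjoint, by elementarity and the absoluteness of well-foundedness. Hence $p[j_i(T)]=p[T]$ in $V^*$, and $M_i$ contains all reals of $V^*$.
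\end{proof}

\section{The absoluteness theorems}

We keep the notation of Section~\ref{construction}. By Lemma~\ref{extra}(1), the posets $\Col(\omega_1,I)$ are the same in $M_0$, $M_1$ and $V^*$.

\begin{proof}[Proof of Theorem~\ref{inv}]
Let $p\in P$. Apply the construction with $P_0$ trivial and $P_1$ equal to the part of $P$ below $p$. Let $C\subseteq\Col(\omega_1,{<}\kappa)$ be generic over $V^*$, and work in a further extension in which $\kappa$ is countable.

We show that for each $i$ there is an $M_i$-generic $C_i\subseteq\Col(\omega_1,{<}\kappa)^{M_i}$ such that
\begin{equation}\label{same}
\Pow(\delta)^{M_i[C_i]}=\Pow(\delta)^{V^*[C]}.
\end{equation}
Choose an increasing sequence $\langle\mu_n:n<\omega\rangle$ in $E(\delta)$ that is cofinal in $\kappa$. Choose an increasing sequence of $M_i$-cardinals $\theta_n$, also cofinal in $\kappa$, such that in $M_i$ we have $\theta_n^{\aleph_0}=\theta_n$ and the poset giving $N^i_{\mu_n}$ has size at most $\theta_n$. Put $I_0=[0,\theta_0]$ and $I_{n+1}=(\theta_n,\theta_{n+1}]$, and define
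\[
B_0=M_i,\qquad B_{n+1}=N^i_{\mu_n}[C\restriction(\theta_n+1)].
\]

By Theorem~\ref{main} and the product lemma, $B_{n+1}$ is an extension of $B_n$ by $R_n\times\Col(\omega_1,I_n)$, where $R_n$ is $\sigma$-closed and has size at most $\theta_n$ in $B_n$. By (F2), this product and $\Col(\omega_1,I_n)$ are both equivalent to $\Col(\omega_1,\theta_n)$. So $B_{n+1}=B_n[F_n]$ for some $B_n$-generic $F_n\subseteq\Col(\omega_1,I_n)$.

The filters $F_n$ combine into a filter $C_i$ all of whose proper initial segments are $M_i$-generic. By the $\kappa$-chain condition, $C_i$ is $M_i$-generic, and
\[
\Pow(\delta)^{M_i[C_i]}=\bigcup_n\Pow(\delta)^{B_n}.
\]
Each $B_n$ is contained in $V^*[C]$. Conversely, a subset of $\delta$ in $V^*[C]$ has a name in $V^*_\kappa$ for a bounded part of the collapse. By Lemma~\ref{extra}(2), it belongs to some $B_n$. This proves \eqref{same}.

Under CH we have $L(\Pow(\RR))=L(\Pow(\omega_1))$. So $M_0[C_0]$ and $M_1[C_1]$ have the same $L(\Pow(\RR))$. The collapse is weakly homogeneous, both embeddings fix $\kappa$ and the reals of $V$, and both send a universally Baire parameter $A$ to $A^*$. By elementarity, the collapses of $V$ and of $V[g_1]$ therefore agree on each statement under consideration. Since $p$ was arbitrary, no condition in $P$ forces disagreement.
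\end{proof}

\begin{lemma}\label{transfer}
Let $\delta$ be supercompact, $P_0,P_1\in V_\delta$, $\varphi$ a $\Sigma^2_2$ formula, and $A$ universally Baire. If $P_1$ forces $\CH+\varphi(A)$, then $P_0$ forces that some $\sigma$-closed poset forces $\CH+\varphi(A)$.
\end{lemma}

\begin{proof}
Apply the construction below an arbitrary condition of $P_0$. The statement $\CH+\varphi(A^*)$ holds in $M_1$, so by (F1) it holds in every $N^1_\mu$. For large $\mu$, both $N^0_\mu$ and $N^1_\mu$ have the same $H(\omega_2)$ as $V^*$. So the statement holds in $N^0_\mu$, which is a $\sigma$-closed extension of $M_0$. The result follows from the elementarity of $j_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{max}]
Suppose that $\CH+\varphi(A)$ can be forced. Consider the following assertion: there are a poset $P$, and trees $T,S$ projecting to $A$ and its complement, such that $P$ forces that $p[T]$ and $p[S]$ are complementary and that $\CH+\varphi(p[T])$ holds. This assertion is true and is $\Sigma_2$ in the parameter $A$. Since $V_\delta\prec_{\Sigma_2}V$, it has a witness in $V_\delta$. Any such pair of trees gives the canonical interpretation of $A$ in $V^P$.

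By Lemma~\ref{transfer} with $P_0$ trivial, some $\sigma$-closed poset forces $\CH+\varphi(A)$ over $V$. By $\Sigma_2$-reflection again, there is such a poset in $V_\delta$. There are fewer than $\delta$ pairs $(\varphi,A)$, so we can choose $\gamma=\gamma^{\aleph_0}<\delta$ bounding the size of one such poset for each relevant pair. By (F2) and (F1), $\Col(\omega_1,\gamma)$ forces all of these statements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{abs}]
(1) Suppose that $V[g]\models\DG$ and that $\CH+\varphi$ can be forced over $V$. Apply Lemma~\ref{transfer} with $\delta$ above both posets. Then some $\sigma$-closed poset forces $\varphi$ over $V[g]$. By (F1) and (F2), so does some $\Col(\omega_1,\gamma)$. Hence $V[g]\models\varphi$. Conversely, every $\Sigma^2_2$ sentence true in $V[g]$ has been forced together with CH.

(2) We use a translation modelled on Robinson's infinite forcing; compare \cite{AV}. For each formula $\varphi$ of set theory, define $\varphi^*$ by recursion. Atomic formulas are unchanged, the translation commutes with the connectives, and
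\[
(\exists x\,\varphi)^*\quad\text{is}\quad
\text{``some $\sigma$-closed poset forces $\exists x\,\varphi^*$''.}
\]

\emph{(a) Each $\varphi^*(\vec a)$ is absolute between a model of ZFC and its $\sigma$-closed extensions.}

Argue by induction on $\varphi$; only the existential step needs comment. Downward absoluteness holds because two-step iterations of $\sigma$-closed posets are $\sigma$-closed. For upward absoluteness, suppose that $R$ adds a witness and that $S$ is $\sigma$-closed. By the induction hypothesis, the witness survives in the extension by $R\times S$. Moreover, $R$ is still $\sigma$-closed after forcing with $S$. This proves (a).

Together with (F2), this shows that if $(\exists x\,\varphi)^*(\vec a)$ holds, then every sufficiently large $\Col(\omega_1,\theta)$ with $\theta^{\aleph_0}=\theta$ forces $\exists x\in H(\omega_2)\ \varphi^*(x,\vec a)$.

\emph{(b) Under $\MP$, for $\vec a\in H(\omega_2)$, we have $H(\omega_2)\models\varphi(\vec a)$ iff $\varphi^*(\vec a)$.}

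Again argue by induction and consider the existential step. The forward direction uses the trivial forcing. Conversely, suppose that $(\exists x\,\varphi)^*(\vec a)$ holds. By (a), the statement $\exists x\in H(\omega_2)\ \varphi^*(x,\vec a)$ can be forced by $\sigma$-closed forcing and then persists under further $\sigma$-closed forcing. By $\MP$ it is true, and the induction hypothesis applies.

\emph{(c) For a sentence $\varphi$, the truth value of $\varphi^*$ cannot be changed by set forcing.}

Let $P$ be a poset and $p\in P$. Take a supercompact $\delta$ with $P\in V_\delta$, and apply the construction to the trivial poset and to $P$ below $p$. We prove the following by induction on formulas $\psi$. If $\mu\in E(\delta)$, if $C\subseteq\Col(\omega_1,{<}\theta)$ is $V^*$-generic for some ordinal $\theta$, and if $\vec a\in N^0_\mu[C]\cap N^1_\mu[C]$, then
\[
N^0_\mu[C]\models\psi^*(\vec a)\iff N^1_\mu[C]\models\psi^*(\vec a).
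\]
Suppose that $N^0_\mu[C]\models(\exists x\,\psi)^*(\vec a)$. Extend $C$ to a $V^*$-generic $C'$ for a sufficiently long collapse. By (a), there is $x\in N^0_\mu[C']$ such that $\psi^*(x,\vec a)$ holds there. Since $x\in V^*[C']$, there is $\mu'\ge\mu$ with $x\in N^1_{\mu'}[C']$.

By (a), $\psi^*(x,\vec a)$ holds in $N^0_{\mu'}[C']$. By the induction hypothesis, it holds in $N^1_{\mu'}[C']$. The latter model is a $\sigma$-closed extension of $N^1_\mu[C]$, so $N^1_\mu[C]\models(\exists x\,\psi)^*(\vec a)$. The converse is symmetric, and the other steps of the induction are trivial.

By (a), $M_0$ and $M_1$ agree on $\varphi^*$. Hence so do $V$ and $V[g_1]$. As $p$ was arbitrary, (c) follows.

By (b) and (c), in every set-generic extension satisfying $\MP$, the structure $H(\omega_2)$ satisfies $\varphi$ iff $V\models\varphi^*$. Since $\MP$ implies CH, this determines third-order arithmetic.
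\end{proof}

\end{document}
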